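# Exact decay exponent of the one-dimensional contact process with local and long-range infection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the contact process on a chain in which the disease passes to first neighbors and also travels by Lévy flights of index α. For Cauchy flights, α = 1, we prove that the critical density decays as ρ(t) = t^{−1/2+o(1)}, however strong the local infection is. The exponent δ therefore exists and equals 1/2 on the whole critical line, apart from its purely local endpoint. We also prove hyperscaling, and we relate all moments of the epidemic size to its mean. The proofs use no small parameter and no scaling hypothesis.

## I. Introduction

The contact process (CP) [1] is the simplest lattice model of an epidemic with recovery. Its transition to the absorbing, disease-free state is a standard example of directed percolation (DP) [2]. In one dimension the density decays at criticality as t^{−δ}, with the numerical value δ ≈ 0.159.

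Diseases carried by vectors suggest an infection rate that falls off with distance as r^{−1−α} [3]. Field theory then gives exponents that vary with α, and mean-field behavior for α < 1/2 [4–6]. The Lévy operator is not renormalized in perturbation theory, which leads to the relation (1−2δ)z = α−1 [4,5], where z is the dynamical exponent. At α = 1 this predicts δ = 1/2. The prediction assumes scaling, and it is derived from an expansion about α = 1/2.

Silveira, de Oliveira and Alves [7] simulated a CP with both local and Lévy infection, and concluded that the local rate λ_h hardly affects the exponents. For α = 1 and 0.1 ≤ λ_h ≤ 3, their estimates of δ lie between 0.48(2) and 0.51(2).

Rigorous knowledge is more limited. Mean-field behavior holds for spread-out oriented models above the upper critical dimension [8]. The critical long-range CP dies out [9]. For the nearest-neighbor chain there are polynomial bounds [10] and hyperscaling [11], but no exact exponent. Hutchcroft obtained exact exponents for *undirected* long-range percolation [12,13]. We know of no proof of an exact non-mean-field value of δ for a translation-invariant CP on ℤ^d. In this work we give one for α = 1, valid for every λ_h.

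Section II defines the model and the tools. Section III states and proves the result, and Sec. IV contains our conclusions.

## II. Model and methods

Each site of ℤ is healthy or infected. In continuous time, an infected site x recovers at rate 1 and infects x+d at rate

$$J(d)=\tfrac12\lambda_h\mathbf 1_{\{|d|=1\}}+\lambda_vD(d),$$

where D is the distribution of the flights. We use only that J is symmetric, that J(0) = 0, and that

$$\text{(U)}\ \ J(d)\le C/d^2\ \text{ for } d\neq0,\qquad\qquad \text{(L)}\ \ J(d)\ge c/d^2\ \text{ for large }|d|.$$

Both conditions hold for α = 1 and λ_v > 0. We call J *critical* if every ℓ¹-neighborhood of J contains a kernel for which the epidemic can survive and a kernel for which it dies out. This covers every point of the phase boundary. From now on J is critical.

Let ξ_t^A be the infected set started from A, and write ξ_t for a single seed at 0. Define

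$$f_t(A)=P(\xi^A_t\ne\emptyset),\quad \rho(t)=f_t(\{0\}),\quad N(t)=E|\xi_t|,\quad m(t)=N(t)/\rho(t).$$

Put χ(t) = ∫₀ᵗN(s)ds and N\*(t) = sup_{s≤t}N(s). The spreading radius R(t) is the least R with E|ξ_t∩[−R,R]| ≥ N(t)/2.

We use the graphical representation by Poisson arrows and recovery marks, with four standard facts [14–16].

1. *Duality.* The sites at time t−s that are joined by a path to (v,t) form a copy of ξ_s^v. In particular, ρ(t) is also the density at time t from a fully infected lattice.
2. *Harris inequality.* Increasing events are positively correlated.
3. *BK inequality.* The probability that several increasing events are realized by disjoint families of paths is at most the product of their probabilities.
4. *Mecke formula.* The mean of a sum over the arrows of a configuration ω is the integral, against the arrow intensity de, of the mean of the summand in ω+e.

At criticality N(t) ≥ 1. Indeed, N is submultiplicative and is continuous in J at fixed t. If N(t₀) < 1, all nearby kernels would die out.

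A *coverage function* is a set function F(A) = ν{B : B∩A ≠ ∅}. Here ν is a translation-invariant measure on subsets of ℤ with F({0}) < ∞, and we call the sets B *targets*. Such a function is monotone and subadditive. Examples are |A| and 1{A≠∅}. If F is a coverage function, so are

$$P_sF(A):=EF(\xi_s^A)\qquad\text{and}\qquad P\big(F(\xi_s^a)>U\text{ for some }a\in A\big).$$

For the first, replace each target by the set of its ancestors. For the second, use the random set of such sites a as the target. We measure the largest values that one seed can produce by the quantile

$$q_L(F,s)=\min\{u\ge0:\ P(F(\xi_s)>u)\le e^{-L}\}.$$

Throughout, T is a large time. We write a ≺ b, or b ≻ a, if for every ε > 0 we have a ≤ T^εb for all large T, uniformly in the other times involved. Constants may depend on J and ε.

## III. Results and discussion

**Theorem.** *Let J be critical and satisfy (U) and (L). As t → ∞,*

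$$\rho(t)=t^{-1/2+o(1)},\qquad R(t)=t^{1+o(1)}N(t),\qquad E|\xi_t|^k=t^{(k-1)/2+o(1)}N(t)^k$$

*for every integer k ≥ 1. The bound ρ(t) ≥ t^{−1/2−o(1)} needs only (U), so it holds for all α ≥ 1.*

The main step, Proposition 5, shows that an epidemic is almost never much larger than its mean conditioned on survival. This gives the regularity of ρ and N, and the lower bound on ρ. The upper bound then follows by comparing the effect of the long flights with their fluctuations.

### A. Rough bounds

Let N_out(s,R) be the mean number of sites reached at time s from the seed by some path that leaves [−R,R].

**Lemma 1.** *For R ≥ 2,*

$$N_{\rm out}(s,R)\le C\,\frac{\log R}{R}\,\chi(s/2)\sup_{s/2\le u\le s}N(u),\tag{1}$$

$$N(s)\le(2R+1)\rho(s/2)^2+N_{\rm out}(s,R).\tag{2}$$

*For t ≥ 2,*

$$N^*(t)\le e^{C\log^2t},\qquad \rho(t)\ge e^{-C\log^2t}.\tag{3}$$

*Proof.* Consider a path from (0,0) to (v,s) that leaves [−R,R]. Either its first half leaves [−R/3,R/3], or its second half leaves v+[−R/3,R/3]. By duality it suffices to treat the first case.

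For each integer 0 ≤ r ≤ R/3, the path uses an arrow out of [−r,r] before time s/2. The mean number of such v is thus at most

$$\int_0^{s/2}du\sum_{|x|\le r<|y|}P(x\in\xi_u)\,J(y-x)\,N(s-u).$$

We average over r, as in [17]. Since Σ_d J(d)min(1,3|d|/R) ≤ C(log R)/R, this gives (1).

If v ∈ ξ_s, then the seed survives to time s/2 and v has an ancestor at time s/2. These events are independent, so

$$P(v\in\xi_s)\le\rho(s/2)^2,\tag{4}$$

and (2) follows.

For t ≥ 1, take R = C′t²N\*(t) with C′ large. Since log N\*(t) ≤ Ct, Eqs. (1) and (2) give N\*(2t) ≤ 2R+1+N\*(2t)/2. Iteration proves the first bound in (3). The second follows from (2) with R = e^{C′log²s}, because N(s) ≥ 1. ∎

### B. The size of a surviving epidemic

The estimate we seek is a counterpart, conditioned on survival, of Hutchcroft's universal tightness theorem [12]. It needs a different proof. In this subsection all times are at most T.

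Order a finite set A as a₁, a₂, …. Let Δ_i be the ν-measure of the targets that are hit by ξ_t^{a_i} and by no earlier ξ_t^{a_j}. Then Y := F(ξ_t^A) = ΣΔ_i and Δ_i ≤ F(ξ_t^{a_i}).

**Lemma 2.** *For 0 < θ ≤ 1/U,*

$$E\Big[e^{\theta Y};\ \max_{a\in A}F(\xi_t^a)\le U\Big]\le e^{\theta(1+\theta U)EY},\qquad \operatorname{Var}Y\le E\sum_i\Delta_i^2.$$

*Translation invariance of ν is not needed.*

*Proof.* Targets that are first hit from different sites of A are reached by disjoint paths. Let σ_n be the nth elementary symmetric polynomial in the Δ_i. Integrating the BK inequality over n targets gives n!Eσ_n ≤ (EY)^n. The case n = 2 is the variance bound.

Put θ′ = θ(1+θU). For 0 ≤ Δ ≤ U we have e^{θΔ} ≤ 1+θ′Δ. On the stated event, therefore, e^{θY} ≤ Σ_n θ′^nσ_n, and the first bound follows. ∎

**Lemma 3.** *Let L ≥ log³T and 0 = s₀ < … < s_n = s, with n ≤ T. Put U_k = q_L(P_{s−s_k}F, s_k−s_{k−1}). Then*

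$$q_{L/2}(F,s)\le2P_sF(\{0\})+2L\sum_kU_k.$$

*Proof.* By a limiting argument we may take all U_k > 0. Consider the martingale X_k = P_{s−s_k}F(ξ_{s_k}). Let 𝒢 be the event that, for every k, no single site of ξ_{s_{k−1}} produces at time s_k a set with P_{s−s_k}F > U_k. Then P(𝒢^c) ≤ nN\*(T)e^{−L}.

Put W = ΣU_k and θ_k = 1/(W+U₁+…+U_k). These numbers satisfy θ_k(1+θ_kU_k) ≤ θ_{k−1}. Applying Lemma 2 in each interval, from the last to the first, gives

$$E\big[e^{X_n/2W};\mathcal G\big]\le e^{X_0/W}.$$

Hence P(X_n > 2X₀+2LW) ≤ (1+nN\*(T))e^{−L}. By (3) this is at most e^{−L/2}. ∎

Let H(t,Λ,L) denote the following statement:

$$q_L(F,s)\,f_s(A)\le\Lambda\,P_sF(A)\quad\text{for all }s\le t,\text{ all coverage functions }F\text{ and all finite }A.$$

Under H, any surviving configuration has a fair chance of producing a nearly maximal value. The next lemma states this in contrapositive form.

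**Lemma 4.** *Assume H(t,Λ,L) with Λ ≥ 1. Let K and p be integers with 2 ≤ K ≤ T, K^p ≥ T and 2^{−p}L ≥ log³T. Fix s ≤ t and write F_u = P_{s−u}F. Suppose that, for some U > 0 and some finite A,*

$$P\Big(\sup_{u\le s}F_u(\xi_u^A)>U\Big)<\frac{f_s(A)}{eK\Lambda}.\tag{5}$$

*Then q_{2^{−p}L}(F,s) ≤ (C₁L)^{p+1}U, where C₁ depends only on J.*

*Proof.* We first draw two consequences of (5). The first is that F_u({0}) ≤ U for all u, since otherwise survival alone would imply the event in (5).

For the second, fix 0 ≤ r ≤ r′ ≤ u ≤ s and define the coverage function

$$G(S)=P\big(F_u(\xi^a_{u-r'})>U\text{ for some }a\in S\big).$$

By H, the left side of (5) is at least

$$EG(\xi^A_{r'})=E\,P_{r'-r}G(\xi_r^A)\ge q_L(G,r'-r)\,f_s(A)/\Lambda .$$

Therefore

$$q_L(G,r'-r)\le1/(eK).\tag{6}$$

We now prove by induction on j ≤ p that

$$P\big(F_u(\xi_{u-r})>(C_1L)^{j+1}U\big)\le e^{-L_j},\qquad L_j=2^{-j}L,\tag{7}$$

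whenever 0 ≤ r ≤ u ≤ s and u−r ≤ K^j. The case j = p is the lemma.

For j = 0 we use F_u(S) ≤ U|S|. Up to time 1, the size of the epidemic is dominated by a Yule process, which has a geometric tail. This proves (7) for a suitable C₁ ≥ 6.

Assume (7) for j, and put V = 3(C₁L)^{j+1}U. Divide an interval [r,u] of length at most K^{j+1} into K equal parts, with endpoints r₀, …, r_K. Start one seed at time r. The *value* of a point (a,r_k) is F_u of the set that it infects at time u. Let Y be the value of the seed.

Call (a,r_k) *bad* if its value exceeds V while each of its descendants at time r_{k+1} has value at most U. Given these descendants, its mean value is F_{r_{k+1}} of their set. By (7), this mean is at most V/3 outside an event of probability e^{−L_j}. Lemma 2 with θ = 1/U then shows that a given point is bad with probability at most e^{−L_j}+e^{−L}. So the epidemic contains a bad point with probability at most 2KN\*(T)e^{−L_j}.

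Suppose that there is no bad point and that Y > y ≥ V. Take the last k at which some infected point has value above V. Then k < K, because values at time u are at most U. Since that point is not bad, some infected point (b,r_{k+1}) has value in (U,V].

The targets that are hit by the epidemic but not by the descendants of b have measure greater than y−V. They are reached by paths that avoid the cluster of b. Thus, after time r_{k+1}, two events occur disjointly: some infected point has value above U, and Y > y−V.

We apply BK conditionally on the state at time r_{k+1}. By (6), the conditional probability of the first event is at most 1/(eK), outside an event of probability e^{−L}. Summing over k gives

$$P(Y>y)\le e^{-1}P(Y>y-V)+3KN^*(T)e^{-L_j}.$$

After ⌈L⌉ iterations, (3) yields P(Y > ⌈L⌉V) ≤ e^{−L_j/2}. This proves (7) for j+1. ∎

**Proposition 5.** *For every ε > 0 there is a constant C such that H(T, T^εL^C, L) holds for all large T and all L ≥ log³T.*

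*Proof.* We first show that, with K and p as in Lemma 4,

$$H(t,\Lambda,L)\ \Longrightarrow\ H\big(\min(\Lambda t,T),\ K(C_1L)^{p+3}\Lambda,\ 2^{-p-1}L\big)\qquad(t\ge1).\tag{8}$$

Put Λ′ = eKΛ and M = (C₁L)^{p+1}. Fix s ≤ min(Λt,T), a coverage function F and a finite nonempty A. Divide [0,s] into n ≤ min(Λ′,T) intervals of length at most t. Define U_k as in Lemma 3, with 2^{−p}L in place of L.

Let X_u = P_{s−u}F(ξ_u^A) and f = f_s(A). For U > 0, put

$$n(U)=\#\{k:U_k>MU\},\qquad \pi=P\big(\sup_uX_u>U\big).$$

Since X is a nonnegative martingale, π ≤ X₀/U. We claim that π ≥ n(U)f/(2Λ′).

This is clear if π ≥ f/2. Otherwise, with probability at least f/2, the process survives to time s and X never exceeds U. Take k with U_k > MU. By Lemma 4, from any state S at time s_{k−1}, the martingale exceeds U during the kth interval with probability at least f_{s_k−s_{k−1}}(S)/Λ′. So it does so *for the first time* in that interval with probability at least f/(2Λ′). These events are disjoint, which proves the claim.

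It follows that n(U) ≤ 2Λ′X₀/(fU). The ith largest of the U_k is therefore at most 2MΛ′X₀/(fi), and

$$\sum_kU_k\le2M\Lambda'(1+\log T)\,X_0/f.$$

Also P_sF({0}) ≤ X₀. Lemma 3 now gives (8).

To start the iteration, let s ≤ 1. Then q_L(F,s) ≤ C₁L·F({0}) and P_sF(A) ≥ f_s(A)F({0}), so H(1,T^εL,L) holds. Take K = ⌈T^{ε²}⌉ and p = ⌈ε^{−2}⌉, and apply (8) ⌈1/ε⌉ times. Each application multiplies the time range by at least T^ε, until it reaches T. The final Λ is at most T^{3ε}L^C. The parameter L loses only a constant factor, for which we compensate at the start. ∎

### C. Regularity and the lower bound

From here on we use Sec. III B with T² in place of T, so that it covers all times up to T².

**Lemma 6.** *For 1 ≤ s ≤ t ≤ 20T, every integer k ≥ 1 and every ε > 0,*

$$E\big[|\xi_t|^k;\ |\xi_t|>T^\varepsilon m(t)\big]\le e^{-c\log^3T},\qquad E|\xi_t|^k\prec N(t)\,m(t)^{k-1},\tag{9}$$

$$m(s)\prec m(t),\qquad s\rho(s)\prec t\rho(t).\tag{10}$$

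*Proof.* Proposition 5, with F = |·| and A = {0}, gives P(|ξ_t| > T^{ε/2}L^Cm(t)) ≤ e^{−L} for all L ≥ log³(T²). Integrating this tail, and using (3) and N ≥ 1, gives (9).

Now fix L = log³(T²) and let q = q_L(|·|,s). By (9), Cauchy–Schwarz and (3), we have N(s) ≤ qρ(s)+o(1). Thus q ≥ m(s)/2. Proposition 5 with A = ξ_{t−s} gives

$$N(t)\succ q\,Ef_s(\xi_{t-s})=q\rho(t).$$

This is the first part of (10).

For the second part, suppose that tρ(t) ≤ T^{−ε}sρ(s) for arbitrarily large T. Take F = f_t, which is a coverage function. For an integer 1 ≤ j ≤ log²T, divide [0,jt] into at most 2jt/s intervals of length at most s. Since P_uF({0}) ≤ ρ(t) for all u, Proposition 5 shows that each U_k in Lemma 3 is ≺ ρ(t)/ρ(s).

Lemma 3 then gives q_{L/2}(f_t,jt) ≤ T^{−ε/2}. Consequently

$$\rho((j+1)t)=Ef_t(\xi_{jt})\le T^{-\varepsilon/2}\rho(jt)+e^{-L/2}.$$

Iterating up to j = ⌊log²T⌋ gives ρ ≤ e^{−c log³T} at a time below T². This contradicts (3). ∎

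Multiplying the two bounds in (10), and then integrating, gives

$$sN(s)\prec tN(t),\qquad \chi(t)\prec tN(t).\tag{11}$$

For T ≤ s ≤ 20T, Eqs. (1) and (11) imply

$$N_{\rm out}(s,R)\le N(s)/2\quad\text{whenever}\quad R\ge T^\varepsilon sN(s/2).\tag{12}$$

By (2), therefore,

$$N(s)\prec sN(s/2)\,\rho(s/2)^2.\tag{13}$$

Since N(s/2) ≺ N(s), we obtain ρ(T)² ≻ 1/T. **This is the lower bound of the theorem.** Condition (L) has not been used so far.

### D. Growth of the mean population

**Lemma 7.** *For T ≤ s ≤ 20T, we have N(T) ≺ N(s) ≺ N(T).*

*Proof.* By (11) and iteration, it suffices to prove N(10T) ≺ N(6T). Suppose instead that N(10T) ≥ T^{10ε}N(6T) for arbitrarily large T. We show that all kernels near J then survive.

Write ρ = ρ(T), and set

$$R=T^{1+\varepsilon}N(6T),\qquad W=\lceil T^{3\varepsilon}R\rceil,\qquad U=T^{1+\varepsilon}N(12T)/\rho,\qquad V=T^\varepsilon U.$$

By (13), N(12T) ≺ Rρ².

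Take a block of 3W sites. Place Poisson seeds on its middle third during [0,T], with intensity h(s) per site. The function h is arbitrary, subject to ∫h = c₀V/W² for a small constant c₀. Let Y be the space-time volume that the seeds infect during [11T,12T] by paths inside the block. We show that Y ≥ V with probability 1−o(1), uniformly in h.

*The mean of Y.* Take (v,u) with u ∈ [11T,12T] and with v+[−R,R] inside the middle third. Let B_s be the set of its ancestors at time s by paths in v+[−R,R], and put Q = ∫h(s)|B_s|ds. By duality and (12), E|B_s| ≥ N(u−s)/2. Equations (9)–(11) and Minkowski's inequality then give

$$EQ\succ VN(10T)/W^2,\qquad EQ^2\prec(EQ)^2/\rho .$$

The point (v,u) is infected with probability at least

$$E(1-e^{-Q})\ge\frac{(EQ)^2}{2(EQ+EQ^2)}\succ\min\{VN(10T)/W^2,\ \rho\}.$$

Integrating over (v,u), we find

$$EY\succ V\min\{TN(10T)/W,\ TW\rho/V\}\succ T^\varepsilon V.$$

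*The variance of Y.* The proof of the variance bound in Lemma 2 applies, with the seeds regarded as arrows. Let Y_z be the volume infected during [11T,12T] by one seed z. Then

$$\operatorname{Var}Y\le U\,EY+E\sum_zY_z^2\,\mathbf 1_{\{Y_z>U\}}.$$

The mean number of seeds is at most e^{C log²T}, so the last term is o(1) by (9)–(11). Chebyshev's inequality gives P(Y < V) = O(T^{−ε}).

*The block construction.* Tile ℤ by such blocks. For j+n even, call (j,n) *good* if the infection that we follow occupies a volume at least V in block j during [11nT, 11nT+T]. By (L), a good (j,n) sends Poisson arrows to the middle thirds of blocks j±1, with integrated intensity at least cV/W² per site. We thin these arrows to intensity c₀V/W², with c₀ = c/2, and use them as seeds. If a block has two good parents, we use only one.

The space-time regions used by different pairs (j,n) are disjoint. Given the earlier generations, each pair with a good parent is therefore good with probability 1−o(1), independently of the other pairs in its generation. Oriented site percolation survives when its parameter is close to 1 [18]. Hence the epidemic survives with positive probability.

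For fixed T the construction involves finitely many rates, and all its estimates have room to spare. It therefore works for every kernel close enough to J. This contradicts criticality. ∎

### E. The upper bound

**Lemma 8.** *For 1 ≤ t ≤ T/2,*

$$T\rho(T)^2\prec t\rho(t)^2+\rho(t)/\rho(T).\tag{14}$$

We bound the effect of the long arrows by their fluctuations, in the spirit of [19,20]. The useful choice is to count only those arrows whose offspring survive for a time of order t.

*Proof.* Write N = N(T) and ρ = ρ(T), and fix ε > 0. Put

$$\ell=\lceil T^\varepsilon N/\rho^2\rceil,\qquad g(d)=J(d)\mathbf 1_{\{\ell\le d<2\ell\}},\qquad \kappa=\sum_dg(d).$$

By (U) and (L), g is of order ℓ^{−2} on its support and κ is of order 1/ℓ.

Let s_k = T+2kt for 0 ≤ k ≤ n = ⌊T/2t⌋. For k < n, consider the arrows e from x to x+d at time s, with ℓ ≤ d < 2ℓ and s ∈ [s_k, s_k+t]. Say that e is *counted* if x ∈ ξ_{s−} and (x+d,s) has a descendant at time s_{k+1}. This event H_e is increasing and does not depend on the presence of e.

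Let Z_k be the number of counted arrows, and let 𝓕_k be the history up to time s_k. Define

$$X=|\xi_{3T}|,\qquad \mathcal M=\sum_{k<n}\big(Z_k-E[Z_k\mid\mathcal F_k]\big).$$

*Step 1: a lower bound on E[X𝓜].* Let D_eX be the increase in X when e is added. It vanishes outside H_e. The Mecke formula and the Harris inequality give

$$\operatorname{Cov}(X,Z_k\mid\mathcal F_k)=\int\Big(E[D_eX\mid\mathcal F_k]+\operatorname{Cov}(X,\mathbf 1_{H_e}\mid\mathcal F_k)\Big)de\ \ge\int E[D_eX\mid\mathcal F_k]\,de .$$

Fix s and d. Let A = ξ_s, and let B be an independent copy of ξ_{3T−s}. By duality, the ancestors of (v,3T) at time s are distributed as v+B. Hence

$$\sum_xE\,D_{(x,x+d,s)}X=E\,\#\{(a,b)\in A\times B:\ A\cap(B+a+d-b)=\emptyset\}.$$

For each pair (a,b), the intersection is nonempty for exactly |A−B| values of d ∈ ℤ, where A−B is the difference set. Moreover E|A−B| = N(3T).

We restrict to the event that |A| and |B| are at most T^{ε/4}N/ρ, and sum over ℓ ≤ d < 2ℓ. By (9), (10) and Lemma 7, the result is at least

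$$\tfrac12\,\ell\,N(s)N(3T-s)-T^{\varepsilon/2}(N/\rho)^2N(3T)\ \succ\ \ell N^2 .$$

The times s fill a set of length at least T/4. Therefore

$$E[X\mathcal M]\succ TN^2/\ell.\tag{15}$$

*Step 2: an upper bound on E𝓜².* Fix k, and write Z = Z_k and I = ∫1_{H_e}de. Then EZ = EI ≺ κtNρ(t).

Consider pairs of counted arrows, e earlier and e′ later, and apply the Mecke formula to e′. Either e is counted without e′, or the head of e is joined to the tail of e′. Pairs of the first kind contribute at most E[ZI]. By the Markov property, pairs of the second kind contribute ≺ κ²tNχ(t)ρ(t). Since 2ZI ≤ Z²/2+2I², we obtain

$$EZ^2\prec EI^2+\kappa tN\rho(t)\big(1+\kappa\chi(t)\big).\tag{16}$$

Let F(S) = Σ_{d∈S}g(d). The past and future of time s are independent. By duality and Minkowski's inequality,

$$\|I\|_2\le\int_{s_k}^{s_k+t}\big\||\xi_s|\big\|_2\ \big\|F(\xi^{\mathbb Z}_{s_{k+1}-s})\big\|_2\,ds .$$

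For u ∈ [t,2t], the variable F(ξ_u^ℤ) has mean κρ(u). We apply the variance bound of Lemma 2 to finite initial sets increasing to ℤ, using Δ_i ≤ (max g)|ξ_u^{a_i}|. With U = T^{ε/2}N/ρ, this gives

$$\operatorname{Var}F(\xi_u^{\mathbb Z})\le\kappa\,(\max g)\Big(U\rho(u)+E\big[|\xi_u|^2;\ |\xi_u|>U\big]\Big)\le C\rho(t)^2/\ell^2.$$

In the last step we used U ≤ ℓρ(t), together with (3), (9) and (10). Since E|ξ_s|² ≺ N²/ρ, it follows that

$$EI^2\prec\frac{t^2N^2\rho(t)^2}{\rho\,\ell^2}.$$

By (10) and (11), χ(t) ≺ tρ(t)N/ρ. So the term containing χ(t) in (16) obeys the same bound. The increments of 𝓜 are orthogonal, and therefore

$$E\mathcal M^2\prec\frac{TtN^2\rho(t)^2}{\rho\,\ell^2}+\frac{TN\rho(t)}{\ell}.\tag{17}$$

*Step 3.* We insert (15), (17) and EX² ≺ N²/ρ into (E[X𝓜])² ≤ EX²·E𝓜². After multiplication by ℓ²ρ²/(TN⁴), this reads

$$T\rho^2\prec t\rho(t)^2+\ell\rho\,\rho(t)/N\le t\rho(t)^2+2T^\varepsilon\rho(t)/\rho .$$

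Since ε is arbitrary, (14) follows. ∎

*Proof of the theorem.* Let a = limsup log(Tρ(T)²)/log T. By Sec. III C, 0 ≤ a ≤ 1. By (10), the last term in (14) is ≺ T/t. Taking t = T^{1−η} with 0 < η < 1, we find

$$a\le\max\{(1-\eta)a,\ \eta\}.$$

Thus a ≤ η for every η, so a = 0. Together with the lower bound, this proves ρ(t) = t^{−1/2+o(1)}.

Equations (11) and (12) give R(T) ≺ TN(T). Equation (4) gives N(T)/2 ≤ (2R(T)+1)ρ(T/2)², so R(T) ≻ TN(T). Finally, the upper bound on the moments is (9). The matching lower bound E|ξ_t|^k ≥ N(t)^k/ρ(t)^{k−1} is Hölder's inequality. ∎

### F. Comparison with earlier results

The theorem gives one exact value for all seven estimates of δ at α = 1 in [7]. It also covers local rates arbitrarily close to the threshold of the ordinary CP. At that threshold, with λ_v = 0, the decay exponent is at most 1/5 [10]. The exponent therefore jumps at the endpoint of the critical line. Any positive rate of Cauchy flights changes the universality class, and no amount of local infection changes δ afterwards.

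If N(t) = t^{θ+o(1)}, the theorem shows that R(t) = t^{1/z+o(1)} with 1/z = 1+θ. The converse also holds. This is the hyperscaling relation θ+2δ = 1/z. It agrees with the estimates θ = 0.20(3) and z = 0.82(2) of [5].

Under the usual finite-size scaling hypothesis, which we have not proved, δ = 1/2 also means z = 2β/ν_⊥. The quasistationary estimates of these two quantities in [7] differ by at most 0.06.

## IV. Conclusions

We have proved that the critical CP with inverse-square infection rates has δ = 1/2, for any symmetric short-range part of the kernel. At α = 1, this turns the numerical observation of [7] about δ, and the field-theoretic prediction of [4,5], into a theorem.

The result has three limits. It does not exclude subpolynomial corrections to the decay. It does not establish the existence of z, its value, or its independence of λ_h. For α > 1 it gives only the bound δ ≤ 1/2, and it says nothing about α < 1.

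Proposition 5 uses the kernel only through its translation invariance, its summability and the first bound in (3). It may therefore help in proving the relation (1−2δ)z = α−1 for other values of α.
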